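\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\GT}{\mathsf{GT}}
\newcommand{\GTh}{\widehat{\mathsf{GT}}}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\Fh}{\widehat{\mathsf{F}}}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\NFI}{\mathsf{NFI}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\PB}{\mathrm{PB}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Ih}{\mathrm{Ih}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
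\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\e}[1]{\textbf{#1}}
\newcommand{\hs}{\heartsuit}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{A finitely presented group that detects\\ the Galois action on child's drawings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Grothendieck proposed to describe the absolute Galois group $G_{\bbQ}$ by finitely many group-theoretic conditions on automorphisms of the free profinite group $\Fh_2$. The Grothendieck-Teichmueller group $\GTh$ is the standard candidate, but it is not known to coincide with $G_{\bbQ}$. We prove that a finite description exists. We construct a finitely presented group $\Gamma \supset \F_2$ such that the automorphisms of $\Fh_2$ induced by conjugation in $\Gh$ form exactly the arithmetic fundamental group of $\bbP^1_{\bbQ} \setminus \{0,1,\infty\}$. Two child's drawings are Galois conjugate if and only if the corresponding subgroups of $\F_2$ become conjugate in every finite quotient of $\Gamma$. We deduce that $G_{\bbQ}$ is the automorphism group of the profinite completion of a finite diagram of finitely presented groups, and that one additional relation cuts $G_{\bbQ}$ out of $\GTh$. The main tool is a profinite version of Higman's embedding theorem. The group $\Gamma$ does not come from algebraic geometry, and we do not decide whether $G_{\bbQ} = \GTh$.
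\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $\F_2 = \langle x, y \rangle$ be the fundamental group of $\bbC \setminus \{0,1\}$. The absolute Galois group $G_{\bbQ}$ acts on the profinite completion $\Fh_2$ by automorphisms
\begin{equation}
\label{T-g}
T_g(x) = x^{\chi(g)}, \qquad T_g(y) = f_g^{-1} y^{\chi(g)} f_g \,.
\end{equation}
Here $\chi$ is the cyclotomic character and $f_g$ lies in the closed commutator subgroup $\Fh_2'$. The pair $\Ih(g) := \big((\chi(g)-1)/2,\, f_g\big)$ satisfies the hexagon and pentagon relations, and this gives the Ihara embedding $\Ih : G_{\bbQ} \hookrightarrow \GTh$ \cite{Belyi}, \cite{Drinfeld}, \cite{Ihara}.

Two problems going back to \cite{Sketch} motivate much of the work on $\GTh$. The first is to describe $G_{\bbQ}$ by a finite amount of group-theoretic data. The second is to find combinatorial invariants that separate the Galois orbits of child's drawings. In \cite{Action}, V. Dolgushev defined an action of $\GT$-shadows \cite{GTshadows} on child's drawings and obtained the inclusions
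\begin{equation}
\label{hierarchy}
\GT^{\hs}(\N)(\cD) \supset \GTh(\cD) \supset G_{\bbQ}(\cD)
\end{equation}
(see also \cite{HS}). The first set is computed in finite quotients of braid groups, and it equals the second one when $\N$ is small enough. So both problems would be solved if $\Ih$ were onto. To our knowledge, this question of Y. Ihara \cite{Ihara-ICM} remains open.

Several substitutes are known. The image of $\Ih$ satisfies further relations \cite{NS}, \cite{NT}, but they are not known to be sufficient. Likewise, the invariants of \cite{Ellenberg} and \cite{Wood} come with no completeness theorem. F. Pop \cite{Pop} and F. Pop and A. Topaz \cite{Pop-Topaz} recovered $G_{\bbQ}$ from the fundamental groups of certain categories of varieties. These descriptions involve infinitely many varieties, or else Galois groups of function fields. Y. Hoshi, S. Mochizuki and S. Tsujimura \cite{HMT} gave a group-theoretic construction of the conjugacy class of $G_{\bbQ}$ in $\GTh$, which does not take the form of a system of equations.

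In this paper, we show that finitely many generators and relations suffice for both problems. We construct (see Theorem \ref{thm:main}) a finitely presented group $\Gamma \supset \F_2$ for which $\Fh_2$ embeds into $\Gh$ and
$$
\cN_{\Gh}(\Fh_2) \big/ \cZ_{\Gh}(\Fh_2) ~\cong~ \pi_1\big(\bbP^1_{\bbQ} \setminus \{0,1,\infty\}\big)
$$
as groups of automorphisms of $\Fh_2$. Here $\cN$ and $\cZ$ stand for the normalizer and the centralizer. Theorem \ref{thm:main} has the following consequences:
\begin{itemize}

\item Corollary \ref{cor:system} says that a pair $(\hat{m}, \hat{f}) \in \Zhat \times \Fh_2'$ comes from $G_{\bbQ}$ if and only if $(x^{2\hat{m}+1},\, \hat{f}^{-1} y^{2\hat{m}+1} \hat{f})$ is conjugate to $(x,y)$ in every finite quotient of $\Gamma$.

\item Corollary \ref{cor:one-relation} replaces this condition by a single relation with no auxiliary unknown. Like the pentagon relation, it is an equation for $(\hat{m}, \hat{f})$ in the profinite completion of a finitely presented group.

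\item Corollary \ref{cor:diagram} identifies $G_{\bbQ}$ with the automorphism group of the profinite completion of a finite diagram of four finitely presented groups.

\item Theorem \ref{thm:drawings} gives a complete system of numerical Galois invariants of child's drawings, indexed by finite $\Gamma$-sets.

\item Corollary \ref{cor:shadows} singles out the $\GT$-shadows that come from $G_{\bbQ}$. If only these are used, the first set in \eqref{hierarchy} shrinks to $G_{\bbQ}(\cD)$.

\end{itemize}

The main step is Theorem \ref{thm:embedding}, which may be of independent interest. It says that the closure of a finitely generated subgroup of any computable product of finite groups embeds into the profinite completion of a finitely presented group, with the generators going to elements of the discrete group.

Let us be explicit about what is not achieved. We do not answer Ihara's question. Grothendieck had in mind conditions of geometric origin, whereas the relations of $\Gamma$ encode an algorithm that lists certain coverings. The construction is effective, but we have not written out the presentation. It gives no faster way to find a Galois orbit than computing Belyi maps \cite{SV}. What is new is that one fixed finite presentation controls all of $G_{\bbQ}$ and all child's drawings at once.

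Our proofs use several known ideas. The passage from a centralizer to a quotient in Subsection \ref{sec:rope} is G. Higman's ``rope trick'' \cite{Higman}. Counter machines were used to control finite quotients in \cite{Gurevich}, \cite{Slobodskoi} and \cite{KMS}; see also \cite{BW} and \cite{Rauzy} for related results. In particular, the comparison of two counters in Claim \ref{cl:clock} is adapted from that line of work. Recording the history of a computation is a standard way to make it reversible \cite{Bennett}. Steinberg groups of finitely presented rings, with finite quotients obtained by truncating degrees, also appear in \cite{OpenAI}. Embeddings of countably based profinite groups into finitely generated ones go back to \cite{LW}. Jarden's theorem on normal automorphisms was applied to Galois child's drawings in \cite{GJ}.

\subsection*{Organization of the paper}
Section \ref{sec:background} collects the results that we quote, and shows that Galois-stable normal subgroups of $\F_2$ can be listed by an algorithm. In Section \ref{sec:embedding}, we prove the embedding theorem. In Section \ref{sec:Gamma}, we construct $\Gamma$ and derive the descriptions of $G_{\bbQ}$. Section \ref{sec:drawings} treats child's drawings and $\GT$-shadows. In Appendix \ref{app:stable}, we show that a closed group of automorphisms of a free profinite group that contains the inner ones is determined by the open subgroups it preserves.

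\subsection{Notational conventions}
For a group $G$, we write $\NFI(G)$ for the set of its normal subgroups of finite index and $\wh{G}$ for its profinite completion. A bar over a subgroup denotes its closure. Homomorphisms of profinite groups are continuous, and a homomorphism of groups is denoted by the same letter as its extension to the completions. We write $\Sym(\Omega)$ and $\Alt(\Omega)$ for the symmetric and the alternating group of a finite set $\Omega$. Rings are associative and unital, modules are left modules, and $\Bbbk := \bbZ/2\bbZ$.

Let $\F$ be a free group with a finite basis. A sequence $(\N_n)_{n \ge 0}$ in $\NFI(\F)$ is \e{computable} if there is an algorithm that, given $n$, returns the images of the basis under a homomorphism from $\F$ to a finite symmetric group with the kernel $\N_n$. Repetitions are allowed.

\section{Background material}
\label{sec:background}

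\subsection{Free profinite groups}
Let $\Phi$ be a free profinite group of finite rank $r \ge 2$. We use three facts.
\begin{itemize}

\item[(F1)] $\Phi$ has finitely many open subgroups of a given index $q$, and each is free profinite of rank $1 + q(r-1)$. The group $\Aut(\Phi)$ is profinite, and the stabilizer in it of an open subgroup of $\Phi$ is open \cite{RZ}.

\item[(F2)] The centralizer of a basis element is the closed subgroup generated by this element \cite{HR}.

\item[(F3)] An automorphism of $\Phi$ that preserves every open normal subgroup is inner \cite{Jarden}.

\end{itemize}
It follows that the centralizer of an open subgroup $U \le \Phi$ is trivial. Indeed, an element $c$ of this centralizer is central in the open subgroup $\langle U, c \rangle$, whose center is trivial by (F1) and (F2).

\subsection{The group $\Pi$ and rational subgroups}
Let $\Pi \le \Aut(\Fh_2)$ be the image of $\pi_1(\bbP^1_{\bbQ} \setminus \{0,1,\infty\})$, acting on its normal subgroup $\Fh_2$ by conjugation. It is a closed subgroup, and it consists of the compositions of inner automorphisms with the automorphisms \eqref{T-g}. The outer action of $G_{\bbQ}$ is faithful \cite{Belyi} and $\Fh_2$ has trivial center. Hence
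$$
\Pi \cong \pi_1(\bbP^1_{\bbQ} \setminus \{0,1,\infty\}), \qquad \Pi / \Inn(\Fh_2) \cong G_{\bbQ}\,.
$$

We view a \e{child's drawing} as the conjugacy class $[H]$ of a finite index subgroup $H \le \F_2$. Two child's drawings $[H]$ and $[H']$ are Galois conjugate if and only if $\ol{H'} = T(\ol{H})$ for some $T \in \Pi$ (see \cite[Section 2]{Action}).

\begin{defi}
A subgroup $\K \in \NFI(\F_2)$ is \e{rational} if $T(\ol{\K}) = \ol{\K}$ for every $T \in \Pi$.
\end{defi}

By (F1), an open subgroup of $\Fh_2$ has a finite $\Pi$-orbit. Intersecting the members of this orbit, we see that every open subgroup contains the closure of a rational subgroup.

\begin{prop}
\label{prop:list}
There is a computable sequence $(\K_n)_{n \ge 0}$ whose terms are exactly the rational subgroups of $\F_2$.
\end{prop}
\begin{proof}
Elements $\K \in \NFI(\F_2)$ correspond to finite Galois extensions $L$ of $\ol{\bbQ}(t)$ unramified outside $\{0,1,\infty\}$, and $\K$ is rational if and only if $L$ is Galois over $\bbQ(t)$. This happens if and only if $L$ is the splitting field over $\ol{\bbQ}(t)$ of a polynomial $P \in \bbQ[t][\xi]$ that is monic in $\xi$ and has non-zero discriminant. For the direction ``only if'', take a primitive element of $L$ over $\ol{\bbQ}(t)$ that is integral over $\bbQ[t]$, and let $P$ be its minimal polynomial over $\bbQ(t)$.

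We run through all monic $P \in \bbQ[t][\xi]$ with non-zero discriminant. Let $Z \subset \bbC$ consist of $0$, $1$ and the roots of the discriminant. The monodromy of the roots of $P$ along a polygonal loop in $\bbC \setminus Z$ with vertices in $\bbQ(i)$ can be computed. Indeed, the part of the curve $P = 0$ over an edge is a semi-algebraic set defined over $\bbQ$, and the connected components of such a set can be computed \cite{BPR}.

So we can test whether the monodromy around each point of $Z \setminus \{0,1\}$ is trivial, i.e. whether the splitting field is unramified outside $\{0,1,\infty\}$. If it is, the monodromy factors through $\F_2$ and its kernel is the corresponding subgroup $\K$. In this case, we output the permutations attached to $x$ and $y$.
\end{proof}

\subsection{Counter machines and Steinberg groups}
\label{sec:machines}
A \e{counter machine} has finitely many states, $\ell$ counters with values in $\bbZ_{\ge 0}$, and finitely many instructions. An instruction $I : q \to q'$ passes from the state $q$ to the state $q'$ and is of one of three types:
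\begin{itemize}
\item it adds $1$ to the $j$-th counter;
\item it subtracts $1$ from the $j$-th counter, and applies only if this counter is positive;
\item it changes no counter, and applies only if the $j$-th counter is zero.
\end{itemize}
We require that at most one instruction applies to any given state and values of the counters.

Counter machines compute all computable functions \cite[Chapter 11]{Minsky}. Hence every computable infinite word in a finite alphabet is \e{printed} by a counter machine, in the following sense. Each instruction is labeled by a letter or by a blank. Started in its initial state with zero counters, the machine runs forever, and the non-blank labels of the executed instructions spell the word.

The \e{Steinberg group} $\St_4(R)$ of a ring $R$ has generators $\xi_{ij}(a)$, where $a \in R$ and $1 \le i \ne j \le 4$, and relations
$$
\xi_{ij}(a)\, \xi_{ij}(b) = \xi_{ij}(a+b), \qquad
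[\xi_{ij}(a), \xi_{jl}(b)] = \xi_{il}(ab) \quad (i \ne l),
$$
$$
[\xi_{ij}(a), \xi_{kl}(b)] = 1 \quad (j \ne k,~ i \ne l).
$$
If the ring $R$ is finitely presented, then the group $\St_4(R)$ is finitely presented \cite[Theorem 3]{KM}.

\section{An embedding theorem for profinite completions}
\label{sec:embedding}

\begin{thm}
\label{thm:embedding}
Let $\F$ be the free group on $z_1, \dots, z_k$ and $(\N_n)_{n \ge 0}$ be a computable sequence in $\NFI(\F)$. There exist a finitely presented group $\Gamma$ and a homomorphism $\iota : \F \to \Gamma$ such that
\begin{itemize}
\item[a)] for every $\M \in \NFI(\Gamma)$, there is $n$ with $\iota^{-1}(\M) \supset \N_0 \cap \dots \cap \N_n$;
\item[b)] for every $n$, there is $\M \in \NFI(\Gamma)$ with $\iota^{-1}(\M) = \N_n$.
\end{itemize}
In particular, $\iota$ identifies the closure of the image of $\F$ in $\prod_n \F/\N_n$ with the closure of $\iota(\F)$ in $\Gh$.
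\end{thm}

The last statement follows from a) and b), which say that the two families of subgroups generate the same topology on $\F$. Conversely, the homomorphisms from a finitely presented group to finite symmetric groups can be listed by an algorithm. So the theorem describes all closures of finitely generated subgroups in profinite completions of finitely presented groups.

We first prove a statement about rings.

\begin{prop}
\label{prop:ring}
There exist a finitely presented ring $R$, a homomorphism $\F \to R^{\times}$ and an element $d \in R$ such that
\begin{itemize}
\item[a)] for every finite quotient of $R$, there is $n$ such that $w d = d$ in this quotient for all $w \in \N_0 \cap \dots \cap \N_n$;
\item[b)] for every $n$, there is a finite quotient $R_n$ of $R$ in which $w = 1$ for all $w \in \N_n$, and $w d \ne d$ for all $w \in \F \setminus \N_n$.
\end{itemize}
\end{prop}

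The idea is to arrange that $d = c_0 + \tau c_1 + \tau^2 c_2 + \cdots$, where $c_n$ is fixed by $\N_n$ and $\tau$ is nilpotent in every finite quotient.

\subsection{An element that is nilpotent in all finite quotients}
Let $C$ be the ring with generators $\alpha, \beta, p, p_+$ and relations
\begin{equation}
\label{clock}
\begin{array}{c}
\alpha \beta = \beta \alpha, \qquad p^2 = p, \qquad p\, \alpha\beta = \alpha\beta\, p, \\[0.2cm]
p\, p_+ = 0, \qquad \alpha p = p_+ \alpha p, \qquad \alpha p_+ = p_+ \alpha p_+ \,.
\end{array}
\end{equation}
We set $\tau := p\, \alpha \beta$.

\begin{claim}
\label{cl:clock}
The image of $\tau$ in any finite ring is nilpotent. For every $n \ge 0$, there is a $C$-module $V_n$, finite dimensional over $\Bbbk$, and a vector $v_n \in V_n$ with $\tau^n v_n \ne 0$.
\end{claim}
\begin{proof}
By induction, the last two relations give $\alpha^t p = p_+ \alpha^t p$ for all $t \ge 1$. Hence $p\, \alpha^t p = 0$. In a finite ring, $\alpha^t = \alpha^{2t}$ for some $t \ge 1$, and then
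$$
\tau^t = p\, \alpha^t \beta^t p = p\, \alpha^{t} (\alpha\beta)^t p = p\, \alpha^t p\, (\alpha\beta)^t = 0.
$$

Let $V_n := \Bbbk[\alpha, \beta]/(\alpha^{n+1}, \beta^{n+1})$, with $\alpha$ and $\beta$ acting by multiplication. Let $p$ (resp. $p_+$) fix the monomials $\alpha^i \beta^j$ with $i = j$ (resp. $i > j$) and kill all other monomials. Then \eqref{clock} holds, and $\tau^n v_n = \alpha^n \beta^n \ne 0$ for $v_n := 1$.
\end{proof}

\subsection{A linear recursion}
Let $B := \bbZ[\F] \otimes_{\bbZ} C$. This ring is finitely presented, and $\tau$ commutes with $\F$ in it.

Schreier's algorithm produces, for each $n$, finitely many words $w_{n,1}, w_{n,2}, \dots$ in the letters $z_i^{\pm 1}$ that generate $\N_n$. We add two letters $\sharp$, $\flat$ and set
$$
\omega_n := \sharp \; w_{n,1} \; \sharp \; w_{n,2} \; \sharp \; \cdots \; \sharp \; \flat \,.
$$
Fix a counter machine that prints the computable word $\omega_0 \omega_1 \omega_2 \cdots$. We identify the blank with $1 \in \F$. Let $s(I)$ be the label of an instruction $I$, let $I_t$ be the instruction executed between the times $t$ and $t+1$, and set $s_t := s(I_t)$ for $t \ge 0$.

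Let $W$ be a $B$-module. For a label $s$ and triples $X = (d, c, b)$, $X' = (d', c', b')$ in $W^3$, we denote by $E_s(X, X')$ the following system of homogeneous linear equations:
\begin{equation}
\label{E-s}
\begin{array}{ll}
d = d', \quad c = c', \quad b = s\, b' & \textrm{if } s \in \{1, z_1^{\pm 1}, \dots, z_k^{\pm 1}\}, \\[0.15cm]
d = d', \quad c = b = c' = b' & \textrm{if } s = \sharp, \\[0.15cm]
d = c + \tau d' & \textrm{if } s = \flat.
\end{array}
\end{equation}
A \e{solution} in $W$ is a sequence $(X_t)_{t \ge 0}$ in $W^3$ that satisfies $E_{s_t}(X_t, X_{t+1})$ for all $t$. We say that the time $t$ belongs to \e{round} $n$ if exactly $n$ of the labels $s_0, \dots, s_{t-1}$ are equal to $\flat$.

\begin{claim}
\label{cl:solutions}
The first two components of a solution take constant values $d_n$, $c_n$ during round $n$, and
\begin{equation}
\label{d-c}
d_n = c_n + \tau d_{n+1}, \qquad w\, c_n = c_n \quad \textrm{for all } w \in \N_n \,.
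\end{equation}
Conversely, any sequence $(d_n, c_n)_{n \ge 0}$ satisfying \eqref{d-c} comes from a solution that vanishes in every round with $d_n = c_n = 0$.
\end{claim}
\begin{proof}
Only the label $\flat$ allows $d$ or $c$ to change, and it gives the first equation in \eqref{d-c}. Immediately before and after each $\sharp$ in round $n$, the third component equals $c_n$. So the steps that spell $w_{n,i}$ give $c_n = w_{n,i}\, c_n$, and the second equation follows.

For the converse, let the third component at a time in round $n$ be $w\, c_n$, where $w$ is the part of the current word $w_{n,i}$ that has not yet been printed. Outside of these words, we take $w = 1$. All equations \eqref{E-s} then hold.
\end{proof}

\subsection{The proof of Proposition \ref{prop:ring}}
We now impose the infinitely many equations $E_{s_t}(X_t, X_{t+1})$ by finitely many relations.

Let $\cM$ be the direct product of $\ell + 1$ free monoids. The $j$-th factor, for $1 \le j \le \ell$, has two letters $a_j$, $e_j$. The last factor has one letter $h_I$ for each instruction $I$. The monoid $\cM$ is finitely presented and cancellative. Let $q_t$ be the state at the time $t$ and let $n_1, \dots, n_{\ell}$ be the values of the counters at this time. We set
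$$
\mu_t := a_1^{n_1} e_1 \cdots a_{\ell}^{n_{\ell}} e_{\ell} \; h_{I_{t-1}} \cdots h_{I_1} h_{I_0} \in \cM.
$$
For an instruction $I$ of the three types listed in Subsection \ref{sec:machines}, we set, respectively,
$$
(\lambda_I, \rho_I) := (1,\, a_j h_I), \qquad (a_j,\, h_I), \qquad (e_j,\, e_j h_I).
$$

\begin{claim}
\label{cl:step}
For every $t \ge 0$, there is $\nu_t \in \cM$ such that, for every instruction $I : q \to q'$ and every $\nu \in \cM$, the following are equivalent:
$$
\textrm{(i) } (q, \lambda_I \nu) = (q_t, \mu_t); \quad
\textrm{(ii) } (q', \rho_I \nu) = (q_{t+1}, \mu_{t+1}); \quad
\textrm{(iii) } I = I_t,~ \nu = \nu_t \,.
$$
Moreover, $\rho_I \nu \ne \mu_0$ for all $I$ and $\nu$.
\end{claim}
\begin{proof}
The element $\lambda_I$ is a left divisor of $\mu_t$ exactly when the counters at the time $t$ satisfy the condition of $I$. So $\mu_t = \lambda_{I_t} \nu_t$ for a unique $\nu_t$, and $\mu_{t+1} = \rho_{I_t} \nu_t$ by the definition of $\rho_I$. Thus (iii) implies (i) and (ii).

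If (i) holds, then $I$ applies at the time $t$, so $I = I_t$. If (ii) holds, then the first letter of the last component of $\mu_{t+1}$ is $h_I$, so again $I = I_t$. In both cases, $\nu = \nu_t$ by cancellation. Finally, $\mu_0$ contains no letter $h_I$.
\end{proof}

For each state $q$, we introduce a triple $Y_q$ of new generators. Let $R$ be the free product of the rings $B$, $\bbZ[\cM]$ and the free ring on these generators, modulo the relations
\begin{equation}
\label{R-relations}
E_{s(I)} \big( Y_q\, \lambda_I,~ Y_{q'}\, \rho_I \big) \qquad \textrm{for all instructions } I : q \to q'.
\end{equation}
The ring $R$ is finitely presented. Multiplying \eqref{R-relations} for $I = I_t$ by $\nu_t$ on the right, we see that $X_t := Y_{q_t} \mu_t$ is a solution in the $B$-module $R$. Let $d_n, c_n \in R$ be the elements from Claim \ref{cl:solutions}, and set $d := d_0$.

\medskip
Let us prove a). In a finite quotient of $R$, we have $\tau^{n+1} = 0$ for some $n$ by Claim \ref{cl:clock}. So \eqref{d-c} gives
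$$
d = c_0 + \tau c_1 + \dots + \tau^n c_n
$$
in this quotient. Since $\tau$ commutes with $\F$, each summand is fixed by $\N_0 \cap \dots \cap \N_n$.

\medskip
Let us prove b). Fix $n$ and consider the finite $B$-module $W := \Bbbk[\F/\N_n] \otimes V_n$. Equations \eqref{d-c} are satisfied in $W$ if we take
\begin{itemize}
\item $c_n = 1 \otimes v_n$ and $c_i = 0$ for $i \ne n$,
\item $d_i = 1 \otimes \tau^{n-i} v_n$ for $i \le n$ and $d_i = 0$ for $i > n$.
\end{itemize}
Let $(X^W_t)_{t \ge 0}$ be the corresponding solution from Claim \ref{cl:solutions}. It has finitely many non-zero terms. The elements $\mu_t$ are distinct, so we may define, for a state $q$ and $\nu \in \cM$,
$$
\varphi(q, \nu) :=
\begin{cases}
X^W_t & \textrm{if } (q, \nu) = (q_t, \mu_t) \textrm{ for some } t, \\
0 & \textrm{otherwise.}
\end{cases}
$$
Choose $L$ such that $\varphi(q, \nu) = 0$ whenever $\nu$ has more than $L$ letters. Let $V$ be the quotient of $\Bbbk[\cM]$ by the span of all such $\nu$. We let the generators of $R$ act on the finite vector space $W \oplus V$ as follows:
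\begin{itemize}
\item $B$ acts on $W$ as above; on $V$, the group $\F$ acts trivially and $\alpha, \beta, p, p_+$ act by zero;
\item the letters of $\cM$ act on $V$ by left multiplication and on $W$ by zero;
\item the three components of $Y_q$ kill $W$ and send $\nu \in V$ to the three components of $\varphi(q, \nu) \in W^3$.
\end{itemize}

Relations \eqref{R-relations} hold on $W$, since all their terms vanish there. On $\nu \in V$, they read
$$
E_{s(I)} \big( \varphi(q, \lambda_I \nu),~ \varphi(q', \rho_I \nu) \big).
$$
If $(I, \nu) = (I_t, \nu_t)$ for some $t$, this is the valid system $E_{s_t}(X^W_t, X^W_{t+1})$. Otherwise both arguments are zero by Claim \ref{cl:step}. Thus $W \oplus V$ is an $R$-module.

Let $R_n$ be the image of $R$ in the ring of endomorphisms of $W \oplus V$. The subgroup $\N_n$ acts trivially. The element $d$ sends $1 \in V$ to $1 \otimes \tau^n v_n \in W$, and the stabilizer of this vector in $\F$ is $\N_n$. Proposition \ref{prop:ring} is proved. \qed

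\subsection{The proof of Theorem \ref{thm:embedding}}
\label{sec:rope}
Let $R$ and $d$ be as in Proposition \ref{prop:ring}. An element $w \in \F$ acts on $\St_4(R)$ by
$$
\xi_{1j}(a) \mapsto \xi_{1j}(w a), \qquad \xi_{i1}(a) \mapsto \xi_{i1}(a w^{-1}),
$$
fixing the other generators. The group $\Lambda := \St_4(R) \rtimes \F$ is finitely presented. We set $u := \xi_{12}(d)$, so that $w u w^{-1} = \xi_{12}(w d)$.

Let $\Gamma$ be obtained from $\Lambda$ by adding generators $\theta$, $\sigma$, $\iota(z_1), \dots, \iota(z_k)$ and, for all $i$ and $j$, the relations
\begin{equation}
\label{rope}
\begin{array}{c}
[\theta,\, u z_i u^{-1}] = 1, \qquad [\sigma,\, z_i] = 1, \qquad [\iota(z_i),\, \theta z_j \theta^{-1}] = 1, \\[0.2cm]
\sigma \, (\theta z_i \theta^{-1})\, \sigma^{-1} = (\theta z_i \theta^{-1}) \, \iota(z_i).
\end{array}
\end{equation}
The group $\Gamma$ is finitely presented, and $\iota$ extends to a homomorphism $\F \to \Gamma$. The last two relations imply that
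\begin{equation}
\label{rope-w}
\sigma \, (\theta w \theta^{-1})\, \sigma^{-1} = (\theta w \theta^{-1}) \, \iota(w) \qquad \textrm{for all } w \in \F.
\end{equation}

\medskip
Let us prove a). Given $\M \in \NFI(\Gamma)$, let $J$ be the set of $a \in R$ for which $\xi_{12}(a)$ is trivial in $\Gamma/\M$. It is an additive subgroup of finite index. It is a two-sided ideal, because
$$
\xi_{12}(ab) = \big[ [\xi_{12}(a), \xi_{23}(b)],\, \xi_{32}(1) \big], \qquad
\xi_{12}(ba) = \big[ \xi_{13}(1),\, [\xi_{31}(b), \xi_{12}(a)] \big].
$$
By Proposition \ref{prop:ring} a), there is $n$ such that $w d - d \in J$ for all $w \in \N_0 \cap \dots \cap \N_n$.

Take such $w$ and compute in $\Gamma/\M$. We have $w = u w u^{-1}$. So $\theta w \theta^{-1} = w$ by the first relation in \eqref{rope}, and this element commutes with $\sigma$ by the second one. Now \eqref{rope-w} gives $\iota(w) = 1$.

\medskip
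Let us prove b). We map $\Lambda$ to the finite group $G := \GL_4(R_n)$, sending $\xi_{ij}(a)$ to the corresponding elementary matrix and $w \in \F$ to $\mathrm{diag}(w,1,1,1)$. The image $P$ of $\F$ is isomorphic to $\F/\N_n$. The matrix $u w u^{-1}$ has the entry $d - w d$ in position $(1,2)$, so it is diagonal only for $w \in \N_n$. Hence the subgroup $A := u P u^{-1}$ satisfies $A \cap P = 1$.

We may therefore define a function $\kappa : G \to P$ by $\kappa(a w) := w$ for $a \in A$, $w \in P$, and $\kappa(g) := 1$ for $g \notin AP$. It satisfies $\kappa(a g) = \kappa(g)$ for all $a \in A$ and $g \in G$.

Let $S := \Sym(G \times P)$. We embed $G$ into $S$ by left multiplication on the first coordinate, and define $\theta \in S$ by
$$
\theta(g, h) := (g,\, \kappa(g) h).
$$
Then $\theta$ commutes with $A$. For $w, g, h \in P$, we have
$$
w (g, h) = (w g,\, h), \qquad \theta w \theta^{-1} (g, h) = (w g,\, w h).
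$$
So the subgroup $D := \langle P,\, \theta P \theta^{-1} \rangle \le S$ preserves the subset $P \times P$ and acts on it by left translations of the group $P \times P$. The second coordinate of the translation is a homomorphism $\epsilon : D \to P$ with
$$
\epsilon(w) = 1, \qquad \epsilon(\theta w \theta^{-1}) = w \qquad (w \in P).
$$

Consider the two embeddings $\delta \mapsto (\delta, 1)$ and $\delta \mapsto (\delta, \epsilon(\delta))$ of $D$ into $S \times P$. Let $S \times P$ act on itself by left multiplication. We get two free actions of $D$ on the same finite set, and any two such actions are isomorphic. Hence there is $\sigma \in \Sym(S \times P)$ with
$$
\sigma \, (\delta, 1)\, \sigma^{-1} = (\delta, \epsilon(\delta)) \qquad \textrm{for all } \delta \in D.
$$

We map $\Lambda$ and $\theta$ to the factor $S$ as above, and we send $\iota(w)$ to the image of $w$ in the factor $P$. Together with $\sigma$, these elements satisfy \eqref{rope}. We obtain a homomorphism $\Gamma \to \Sym(S \times P)$ whose kernel $\M$ satisfies $\iota^{-1}(\M) = \N_n$. Theorem \ref{thm:embedding} is proved. \qed

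\section{The group $\Gamma$ and finite descriptions of $G_{\bbQ}$}
\label{sec:Gamma}

\begin{thm}
\label{thm:main}
There exists a finitely presented group $\Gamma \supset \F_2$ with the following properties:
\begin{itemize}
\item[a)] the induced homomorphism $\Fh_2 \to \Gh$ is injective;
\item[b)] for every $T \in \Pi$, there is $\gamma \in \Gh$ such that $T(w) = \gamma w \gamma^{-1}$ for all $w \in \Fh_2$;
\item[c)] if $\gamma \in \Gh$ and both $U$ and $\gamma U \gamma^{-1}$ are open subgroups of $\Fh_2$, then there is $T \in \Pi$ such that $T(w) = \gamma w \gamma^{-1}$ for all $w \in U$.
\end{itemize}
\end{thm}
\begin{proof}
Let $(\K_n)_{n \ge 0}$ be the sequence from Proposition \ref{prop:list}. Let $\Omega_n$ be a disjoint union of an even number of copies of $\F_2/\K_n$. We take the least even numbers for which $5 \le |\Omega_0| < |\Omega_1| < \cdots$. A permutation of $\F_2/\K_n$, applied to all copies, is an even permutation of $\Omega_n$.

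Let $\F \supset \F_2$ be the free group on $x, y, x', y'$. We define $\psi_n : \F \to \Alt(\Omega_n)$ by letting $x, y$ act by left multiplication and sending $x', y'$ to a pair of generators of $\Alt(\Omega_n)$, found by exhaustive search. The sequence $\N_n := \ker(\psi_n)$ is computable, and $\N_n \cap \F_2 = \K_n$. The groups $\Alt(\Omega_n)$ are simple and pairwise non-isomorphic, so $\F$ has dense image in their product.

Let $\Gamma$ and $\iota$ be given by Theorem \ref{thm:embedding}. Then
\begin{equation}
\label{product}
\ol{\iota(\F)} ~\cong~ \prod_{n \ge 0} \Alt(\Omega_n).
\end{equation}
Moreover, for every $n$, there is $\M_n \in \NFI(\Gamma)$ such that
\begin{equation}
\label{K-n}
\ol{\K}_n = \ker \big( \Fh_2 \to \Gamma/\M_n \big).
\end{equation}

The intersection of all $\ol{\K}_n$ is trivial, so \eqref{K-n} implies a). In particular, we may identify $\F_2$ with $\iota(\F_2)$.

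An element $T \in \Pi$ induces an automorphism of $\Fh_2/\ol{\K}_n = \F_2/\K_n$, and hence an element $\gamma_n \in \Alt(\Omega_n)$. For $w \in \Fh_2$, we have $\gamma_n \psi_n(w) \gamma_n^{-1} = \psi_n(T(w))$. By \eqref{product}, the sequence $(\gamma_n)_{n \ge 0}$ defines an element of $\Gh$. This proves b).

Let us prove c). Set $U' := \gamma U \gamma^{-1}$. If $\ol{\K}_n \subset U \cap U'$, then \eqref{K-n} gives
\begin{equation}
\label{gamma-K}
\gamma \, \ol{\K}_n \, \gamma^{-1} = \gamma \, (U \cap \ol{\M}_n) \, \gamma^{-1} = U' \cap \ol{\M}_n = \ol{\K}_n \,.
\end{equation}
Choose one such subgroup and call it $\Phi$. By (F1), it is a free profinite group of finite rank $\ge 2$. The restrictions of the elements of $\Pi$ form a closed subgroup of $\Aut(\Phi)$ that contains $\Inn(\Phi)$.

An open subgroup of $\Phi$ that is preserved by $\Pi$ is normal in $\Fh_2$, because $\Pi \supset \Inn(\Fh_2)$. So it is one of the subgroups $\ol{\K}_n$, and by \eqref{gamma-K} it is normalized by $\gamma$. Proposition \ref{prop:stable} from Appendix \ref{app:stable} now gives $T \in \Pi$ that agrees on $\Phi$ with the conjugation by $\gamma$.

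Let $w \in U$. For $v \in \Phi$, we have $w v w^{-1} \in \Phi$ and hence
$$
T(w) \, T(v) \, T(w)^{-1} = \gamma \, w v w^{-1} \gamma^{-1} = (\gamma w \gamma^{-1}) \, T(v) \, (\gamma w \gamma^{-1})^{-1}.
$$
So the element $T(w)^{-1} \gamma w \gamma^{-1}$ of $\Fh_2$ centralizes the open subgroup $\Phi$. It is therefore trivial.
\end{proof}

From now on, $\Gamma$ denotes the group from Theorem \ref{thm:main}.

\begin{remark}
\label{rem:scope}
The only arithmetic input in this proof is Proposition \ref{prop:list}. The theorem holds for any closed subgroup of $\Aut(\Fh_2)$ that contains $\Inn(\Fh_2)$ and whose invariant open subgroups can be listed by an algorithm.
\end{remark}

\subsection{$G_{\bbQ}$ as a limit of finite groups}
For $\M \in \NFI(\Gamma)$, let $F_{\M}$ be the image of $\F_2$ in $\Gamma/\M$, and set
$$
\mathcal{W}(\M) := \cN_{\Gamma/\M}(F_{\M}) \big/ \big( F_{\M} \cdot \cZ_{\Gamma/\M}(F_{\M}) \big).
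$$
These finite groups form an inverse system. The next statement does for $G_{\bbQ}$ what \cite[Theorem 3.8]{GTshadows} does for $\GTh$.

\begin{cor}
\label{cor:limit}
Conjugation induces isomorphisms
$$
\cN_{\Gh}(\Fh_2) \big/ \cZ_{\Gh}(\Fh_2) \cong \Pi, \qquad \varprojlim_{\M} \mathcal{W}(\M) \cong G_{\bbQ} \,.
$$
\end{cor}
\begin{proof}
The first isomorphism follows from parts b) and c) of Theorem \ref{thm:main} with $U = \Fh_2$. The groups $F_{\M}$, their normalizers and their centralizers have the limits $\Fh_2$, $\cN_{\Gh}(\Fh_2)$ and $\cZ_{\Gh}(\Fh_2)$. Inverse limits of finite groups preserve exact sequences, so $\varprojlim \mathcal{W}(\M) \cong \Pi/\Inn(\Fh_2)$.
\end{proof}

\subsection{Equations for the image of the Ihara embedding}

\begin{cor}
\label{cor:system}
A pair $(\hat{m}, \hat{f}) \in \Zhat \times \Fh_2'$ belongs to $\Ih(G_{\bbQ})$ if and only if the system
\begin{equation}
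\label{system}
\gamma\, x\, \gamma^{-1} = x^{2\hat{m}+1}, \qquad \gamma\, y\, \gamma^{-1} = \hat{f}^{-1} y^{2\hat{m}+1} \hat{f}
\end{equation}
has a solution $\gamma$ in every finite quotient of $\Gamma$.
\end{cor}
\begin{proof}
By compactness, the condition means that \eqref{system} has a solution in $\Gh$. For a pair in $\Ih(G_{\bbQ})$, a solution exists by Theorem \ref{thm:main} b).

Conversely, let $\gamma \in \Gh$ be a solution. Then $\gamma \Fh_2 \gamma^{-1} \subset \Fh_2$. This inclusion is an equality, as one sees by comparing orders in the finite quotients of $\Gamma$. By Theorem \ref{thm:main} c), there are $g \in G_{\bbQ}$ and $v \in \Fh_2$ such that $\gamma w \gamma^{-1} = v\, T_g(w)\, v^{-1}$ for all $w \in \Fh_2$.

Passing to the abelianization, we get $2\hat{m}+1 = \chi(g) \in \Zhat^{\times}$. Comparing \eqref{system} with \eqref{T-g}, we see that $v$ commutes with $x$ and $\hat{f} v f_g^{-1}$ commutes with $y$. By (F2), $v = x^{a}$ and $\hat{f} x^{a} f_g^{-1} = y^{b}$ for some $a, b \in \Zhat$. In the abelianization, this gives $a = b = 0$. Thus $(\hat{m}, \hat{f}) = \Ih(g)$.
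\end{proof}

For $\M \in \NFI(\Gamma)$, we denote by $\cS(\M) \subset \Zhat \times \Fh_2'$ the set of pairs for which \eqref{system} has a solution in $\Gamma/\M$. These sets are open and closed, they decrease as $\M$ decreases, and
\begin{equation}
\label{S-M}
\bigcap_{\M \in \NFI(\Gamma)} \cS(\M) = \Ih(G_{\bbQ}).
\end{equation}
A second application of Theorem \ref{thm:embedding} removes the unknown $\gamma$.

\begin{cor}
\label{cor:one-relation}
There exist a finitely presented group $\Delta$ and elements $x, y, u, v \in \Delta$ with the following property. A pair $(\hat{m}, \hat{f}) \in \Zhat \times \Fh_2'$ (in particular, an element of $\GTh$) belongs to $\Ih(G_{\bbQ})$ if and only if
\begin{equation}
\label{one-relation}
\big[\, y^{\hat{m}} \hat{f}(x,y) \; u \; \hat{f}(x,y)^{-1} y^{-\hat{m}},~ v \,\big] = 1 \qquad \textrm{in } \wh{\Delta}.
\end{equation}
\end{cor}
\begin{proof}
For a homomorphism $\pi : \Gamma \to S_n$, we set
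$$
O_{\pi} := \big\{ \pi(y^{\hat{m}} \hat{f}) ~|~ (\hat{m}, \hat{f}) \in \cS(\ker \pi) \big\} \subset S_n \,.
$$
This set can be computed from $\pi$, since only the residue of $\hat{m}$ modulo $n!$ and the element $\pi(\hat{f}) \in [\pi(\F_2), \pi(\F_2)]$ matter.

We claim that $(\hat{m}, \hat{f}) \in \Ih(G_{\bbQ})$ if and only if $\pi(y^{\hat{m}} \hat{f}) \in O_{\pi}$ for all $\pi$. One direction follows from \eqref{S-M}. For the other one, \eqref{S-M} and compactness give a pair $(\hat{m}_1, \hat{f}_1) \in \Ih(G_{\bbQ})$ with $y^{\hat{m}_1} \hat{f}_1 = y^{\hat{m}} \hat{f}$ in $\Gh$, and hence in $\Fh_2$. The abelianization shows that $\hat{m}_1 = \hat{m}$, and so $\hat{f}_1 = \hat{f}$.

For each $\pi : \Gamma \to S_n$ and each $g \in S_n \setminus O_{\pi}$, we let the free group on $x, y, u, v$ act on $S_n \times \{1,2,3\}$ as follows:
\begin{itemize}
\item $x$ and $y$ multiply the first coordinate on the left by $\pi(x)$ and $\pi(y)$;
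\item $u$ is the transposition of $(1_{S_n}, 1)$ and $(1_{S_n}, 2)$;
\item $v$ is the transposition of $(g, 2)$ and $(g, 3)$.
\end{itemize}
For $w \in \Fh_2$, the element $w u w^{-1}$ acts as the transposition of $(\pi(w), 1)$ and $(\pi(w), 2)$. So the commutator in \eqref{one-relation} acts trivially if and only if $\pi(y^{\hat{m}} \hat{f}) \ne g$.

Since $\Gamma$ is finitely presented, the pairs $(\pi, g)$ can be listed by an algorithm. Thus the kernels of these actions form a computable sequence. Let $\Delta$ be the group that Theorem \ref{thm:embedding} assigns to it. The commutator in \eqref{one-relation} is trivial in $\wh{\Delta}$ if and only if it is trivial in all these actions, i.e. if and only if $\pi(y^{\hat{m}} \hat{f}) \in O_{\pi}$ for all $\pi$.
\end{proof}

\subsection{$G_{\bbQ}$ as the automorphism group of a finite diagram}
Consider a diagram of groups and homomorphisms. As is customary for the Teichmueller tower, an \e{automorphism of its profinite completion} is a collection of elements $\alpha_V \in \Out(\wh{V})$, one for each vertex $V$, such that, for every arrow $\phi : V \to V'$, the homomorphisms $\alpha_{V'} \circ \phi$ and $\phi \circ \alpha_V$ differ by an inner automorphism of $\wh{V'}$.

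Let $\F$ be the free group on $z_1, \dots, z_k$, with $k \ge 4$ large enough for $\F$ to map onto $\Gamma$. Let $e$ be the endomorphism of $\F$ that kills $z_k$ and fixes the other generators. We consider the diagram
\begin{equation}
\label{diagram}
\bbZ ~\xrightarrow{~1 \,\mapsto\, z_1~}~ \F ~\twoheadrightarrow~ \Gamma ~\hookleftarrow~ \F_2
\end{equation}
with finitely many additional arrows $\F \to \F$, namely $e$ and a finite set of generators of $\Aut(\F)$.

\begin{cor}
\label{cor:diagram}
The assignment $(\alpha_V) \mapsto \alpha_{\F_2}$ is an isomorphism from the automorphism group of the profinite completion of \eqref{diagram} onto $G_{\bbQ} \le \Out(\Fh_2)$.
\end{cor}
\begin{proof}
Let $(\alpha_V)$ be an automorphism. It is also compatible with compositions of arrows and with all elements of $\Aut(\F)$. Let $\lambda := \alpha_{\bbZ} \in \Zhat^{\times}$ and $A := \langle z_1, \dots, z_{k-1} \rangle$. The image of $e$ on $\Fh$ is $\ol{A} \cong \wh{A}$. So, by compatibility with $e$, the class $\alpha_{\F}$ has a representative $\alpha$ with $\alpha(\ol{A}) = \ol{A}$.

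Every $w \in A$ equals $e(w z_k)$, and $w z_k$ is the image of $z_1$ under an automorphism of $\F$. Hence $\alpha(w)$ is conjugate to $w^{\lambda}$ in $\Fh$. Applying $e$, we see that these two elements are conjugate in $\ol{A}$. An open normal subgroup $N \le \ol{A}$ is the closure of $N \cap A$, so $\alpha(N) \subset N$. Since the indices agree, $\alpha(N) = N$. By (F3), $\alpha$ agrees on $\ol{A}$ with an inner automorphism of $\Fh$.

By compatibility with the cyclic permutation of the generators, $\alpha$ also agrees with an inner automorphism on $\langle z_2, \dots, z_k \rangle$. The two conjugating elements differ by an element that commutes with $z_2$ and $z_3$, so they coincide by (F2). Thus $\alpha_{\F} = 1$, which implies that $\alpha_{\bbZ} = 1$ and $\alpha_{\Gamma} = 1$.

The only remaining condition is that $\alpha_{\F_2}$ be induced by a conjugation in $\Gh$. By Theorem \ref{thm:main}, this holds exactly for $\alpha_{\F_2} \in \Pi/\Inn(\Fh_2) = G_{\bbQ}$.
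\end{proof}

\section{Galois orbits of child's drawings}
\label{sec:drawings}

\subsection{A complete system of invariants}
A finite $\Gamma$-set $\Omega$ is simply a tuple of permutations that satisfies a fixed finite list of relations. For a child's drawing $\cD = [H]$, we denote by $\nu_{\Omega}(\cD)$ the number of points of $\Omega$ fixed by $H$. If $\cD$ is given by a permutation pair $(c_1, c_2)$ of degree $d$, then $\nu_{\Omega}(\cD)$ is the number of maps $\phi : \{1, \dots, d\} \to \Omega$ such that
$$
\phi \circ c_1 = x \circ \phi, \qquad \phi \circ c_2 = y \circ \phi.
$$

\begin{thm}
\label{thm:drawings}
For child's drawings $\cD = [H]$ and $\cD' = [H']$, the following are equivalent:
\begin{itemize}
\item[a)] $\cD$ and $\cD'$ are Galois conjugate;
\item[b)] the images of $H$ and $H'$ are conjugate in every finite quotient of $\Gamma$;
\item[c)] $\nu_{\Omega}(\cD) = \nu_{\Omega}(\cD')$ for every finite $\Gamma$-set $\Omega$.
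\end{itemize}
\end{thm}
\begin{proof}
By compactness, b) holds if and only if $\ol{H}$ and $\ol{H'}$ are conjugate in $\Gh$. By parts b) and c) of Theorem \ref{thm:main}, this means that $\ol{H'} = T(\ol{H})$ for some $T \in \Pi$. So a) and b) are equivalent.

Conjugate permutation groups fix the same number of points, so b) implies c).

Assume c). Let $Q$ be a finite quotient of $\Gamma$ and let $H_Q$, $H'_Q$ be the images of $H$, $H'$. The group $H$ has a fixed point in $\Omega := Q/H_Q$, and hence so does $H'$. Thus $H'_Q$ is contained in a conjugate of $H_Q$. By symmetry, the two subgroups have the same order, and so they are conjugate.
\end{proof}

\subsection{Arithmetical $\GT$-shadows}
We use the notation of \cite{Action}. For $\N \in \NFI_{\PB_4}(\B_4)$, a charming $\GT$-shadow $[m, f] \in \GT^{\hs}(\N)$ is an element of the finite set
\begin{equation}
\label{finite-set}
\bbZ / N_{\mathrm{ord}} \bbZ ~\times~ \F_2 / \N_{\F_2} \,.
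\end{equation}
Following \cite{BDHP}, we call it \e{arithmetical} if it is the image of an element of $\Ih(G_{\bbQ})$. For $\M \in \NFI(\Gamma)$, let $\GT^{\hs}(\N; \M)$ be the set of charming $\GT$-shadows with the target $\N$ that have a representative $(m, f) \in \bbZ \times [\F_2, \F_2]$ for which \eqref{system} can be solved in $\Gamma/\M$.

\begin{cor}
\label{cor:shadows}
For every $\N \in \NFI_{\PB_4}(\B_4)$ and every sufficiently small $\M \in \NFI(\Gamma)$, the set $\GT^{\hs}(\N; \M)$ consists exactly of the arithmetical $\GT$-shadows with the target $\N$. For such $\M$ and every child's drawing $\cD$ subordinate to $\N$,
$$
\GT^{\hs}(\N; \M)(\cD) = G_{\bbQ}(\cD).
$$
\end{cor}
\begin{proof}
The set $\cS(\M)$ is open, and $\bbZ \times [\F_2, \F_2]$ is dense in $\Zhat \times \Fh_2'$. Hence $\GT^{\hs}(\N; \M)$ is the intersection of $\GT^{\hs}(\N)$ with the image of $\cS(\M)$ in \eqref{finite-set}. By \eqref{S-M} and compactness, this image coincides with the image of $\Ih(G_{\bbQ})$ for all sufficiently small $\M$. Since arithmetical $\GT$-shadows are charming, the first statement follows. The second one holds because $g \in G_{\bbQ}$ acts on $\cD$ in the same way as its $\GT$-shadow \cite[Theorem 3.2]{Action}.
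\end{proof}

\appendix

\section{A group of automorphisms is determined by its invariant open subgroups}
\label{app:stable}

Let $\Phi$ be a free profinite group of finite rank $r \ge 2$. For $\mathcal{G} = \Inn(\Phi)$, the following statement is (F3).

\begin{prop}
\label{prop:stable}
Let $\mathcal{G} \le \Aut(\Phi)$ be a closed subgroup that contains $\Inn(\Phi)$. If $T \in \Aut(\Phi)$ preserves every open subgroup preserved by $\mathcal{G}$, then $T \in \mathcal{G}$.
\end{prop}

We call an open normal subgroup $M \le \Phi$ \e{prime} if $\Phi/M$ has exactly one minimal normal subgroup and this subgroup is non-Abelian. We write this subgroup as $M^+/M$.

\begin{claim}
\label{cl:prime}
Let $M$ be prime and $M_1, \dots, M_k$ be open normal subgroups with $M_1 \cap \dots \cap M_k \subset M$. Then $M_i \subset M$ for some $i$.
\end{claim}
\begin{proof}
Otherwise the image of each $M_i$ in $\Phi/M$ contains the non-trivial perfect group $M^+/M$. So does the image of the iterated commutator $[\dots[M_1, M_2], \dots, M_k]$. But this commutator lies in $M_1 \cap \dots \cap M_k \subset M$.
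\end{proof}

\begin{claim}
\label{cl:exists}
Let $N \le \Phi$ be an open normal subgroup. For every sufficiently large $l$, there is a prime subgroup $M$ such that $M^+ = N$ and $N/M$ is a direct power of the alternating group $A_l$.
\end{claim}
\begin{proof}
Let $q := |\Phi : N|$. By (F1), $N$ is free profinite of rank $\rho = 1 + q(r-1)$, and each of the finitely many subgroups $U \supsetneq N$ has rank at most $\rho - 1$.

The probability that two random elements generate $A_l$ tends to $1$ as $l \to \infty$ \cite{Dixon}. So, for large $l$, there are at least $|A_l|^{\rho}/2$ surjections $N \to A_l$. On the other hand, each $U \supsetneq N$ has at most $(2|A_l|)^{\rho - 1}$ homomorphisms to $S_l$. Hence, for large $l \ge 7$, some surjection $\psi : N \to A_l$ does not extend to a homomorphism $U \to S_l$ for any $U \supsetneq N$.

Let $K := \ker(\psi)$. The normalizer of $K$ in $\Phi$ acts on $N/K \cong A_l$ by conjugation. This gives a homomorphism to $\Aut(A_l) = S_l$ that extends $\psi$. So the normalizer is $N$, and $K$ has exactly $q$ conjugates. Let $M$ be their intersection. Then $N/M \cong A_l^{\,q}$, and $\Phi/N$ permutes the factors simply transitively. Therefore $N/M$ is a minimal normal subgroup of $\Phi/M$ with trivial centralizer. Any other minimal normal subgroup would centralize it, so there is none.
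\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
We first show that, for every open normal subgroup $N$,
\begin{equation}
\label{one-N}
T(N) = g(N) \qquad \textrm{for some } g \in \mathcal{G}.
\end{equation}
Choose a prime subgroup $M$ with $M^+ = N$. Its $\mathcal{G}$-orbit is finite, so the intersection $M^*$ of this orbit is open and preserved by $\mathcal{G}$. Hence $T(M) \supset T(M^*) = M^*$. The subgroup $T(M)$ is prime, so Claim \ref{cl:prime} gives $g \in \mathcal{G}$ with $g(M) \subset T(M)$. The indices agree, so $g(M) = T(M)$. Thus $g(N) = g(M)^+ = T(M)^+ = T(N)$.

Next, let $N_1, \dots, N_k$ be open normal subgroups. By Claim \ref{cl:exists}, there are prime subgroups $M_i$ with $M_i^+ = N_i$ and with $N_i/M_i$ a power of $A_{l_i}$. We take the integers $l_i$ distinct and so large that $|A_{l_i}| > |\Phi : N_j|$ for all $i$ and $j$. Then $A_{l_i}$ is a composition factor of $\Phi/M_j$ only for $j = i$.

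By \eqref{one-N}, there is $g \in \mathcal{G}$ such that $T' := g^{-1} T$ preserves $M_1 \cap \dots \cap M_k$. The prime subgroup $T'(M_i)$ contains this intersection, and hence it contains some $M_j$. Since $A_{l_i}$ is a composition factor of $\Phi/T'(M_i)$, we have $j = i$. So $T'(M_i) = M_i$ and $T'(N_i) = N_i$. In other words, $T(N_i) = g(N_i)$ for all $i$.

We have shown that the closed subsets $\{ g \in \mathcal{G} ~|~ g(N) = T(N) \}$ of the compact group $\mathcal{G}$ have the finite intersection property. If $g$ lies in all of them, then $g^{-1} T$ preserves every open normal subgroup. By (F3), $g^{-1} T$ is inner, and so $T \in \mathcal{G}$.
\end{proof}

\end{document}
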